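# Schur's lemma fails for Einstein–Finsler metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Finsler metric is Einstein if $\mathrm{Ric}=K(x)F^2$. It has been an open question whether $K$ must be constant in dimension $n\ge3$, as it is for Riemannian metrics. We show that the answer is no. For every $n\ge 3$ we construct complete, reversible, strongly convex, real-analytic Einstein–Finsler metrics on $\mathbb R^n$ with nonconstant $K$. The function $K$ can be prescribed in an infinite-dimensional class. The metrics are general $(\alpha,\beta)$-metrics in the sense of Yu and Zhu.

## 1. Introduction

Schur's lemma says that a connected Riemannian manifold of dimension $n\ge3$ with $\mathrm{Ric}=K(x)g$ has constant $K$. Whether this holds for Finsler metrics with $\mathrm{Ric}(x,y)=K(x)F(x,y)^2$ is a well-known question; see Bao and Robles [2].

**Previous results.** Robles [8] proved the lemma for Randers metrics, and Deng, Kertész and Yan [4] proved it for Berwald metrics. The strongest general results I know are due to Villaseñor [10], who proved it for all weakly Landsberg metrics and for all metrics with quadratic Ricci scalar. His paper also surveys other special cases. The Einstein equation for spherically symmetric metrics was derived by Mo and Zhou [7]; see also [9]. The general question is still recorded as open in the 2026 papers [1, 5].

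**The new result.** Let $U=\{\mu\in\mathbb C:\ |\operatorname{Im}\mu|<1+\operatorname{Re}\mu\}$.

**Theorem 1.** *For each $n\ge3$ there are $\varepsilon_0,C>0$, with $C\varepsilon_0<1$, such that the following holds. Let $K$ be holomorphic on $U$ and real on $U\cap\mathbb R$, with*
$$|K(\mu)|\le\varepsilon(1+|\mu|)^{-5/4},\qquad \varepsilon\le\varepsilon_0 .$$
*Then there is a reversible Finsler metric*
$$F=|y|\,\phi\Big(|x|^2,\frac{\langle x,y\rangle}{|y|}\Big)$$
*on $\mathbb R^n$, real-analytic on $\mathbb R^n\times(\mathbb R^n\setminus0)$, such that*
$$\mathrm{Ric}(x,y)=K(|x|^2)\,F(x,y)^2 .$$
*The eigenvalues of its fundamental tensor lie in $[1-C\varepsilon,1+C\varepsilon]$ for all $x$ and all $y\ne0$. In particular, $F$ is strongly convex and complete.*

Taking $K$ to be a small multiple of $e^{-\mu}$ gives:

**Corollary 2.** *Schur's lemma for the Ricci curvature of Finsler metrics is false in every dimension $n\geq 3$, even for complete, reversible, real-analytic metrics. For every small real $t$, there is such a metric on $\mathbb R^n$ with $\mathrm{Ric}=t\,e^{-|x|^2}F^2$.*

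We do not decide whether there are also counterexamples on closed manifolds.

**Method.** We start from the idea of Yu and Zhu [11]. An $(\alpha,\beta)$-norm is a norm whose indicatrix is a hypersurface of revolution, and one may let its profile vary with $\|\beta\|_\alpha^2$. When $\beta$ is closed and conformal, a geometric condition then becomes a PDE in two variables. They applied this to projective flatness. We apply it to the Einstein condition, with $\alpha=|y|$ and $\beta=\langle x,y\rangle$.

We describe the profile on the cotangent side, using the conserved angular momentum as a coordinate. The linearized Ricci operator can then be inverted by solving first-order ordinary differential equations and one Abel equation. In suitable spaces of holomorphic functions this inverse loses no derivatives, so the implicit function theorem applies.

Combining Clairaut's integral with Abel inversion is classical. Cotangent ovals and Abel inversion were also used recently by Li, Mao and Zhou [6] for a different problem, the construction of Landsberg surfaces. From Finsler geometry we need only standard facts on geodesics and Jacobi fields [3, Ch. 5].

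## 2. The metrics and their Ricci curvature

We use independent variables $(\lambda,\rho)$ and put
$$\sigma=\rho-\lambda,\qquad D=\partial/\partial\rho,\qquad \nu=(n-1)/2\ge1 .$$
A subscript $\lambda$ denotes $\partial/\partial\lambda$. Thus $D\sigma=1$ and $\sigma_\lambda=-1$.

For a function $z(\lambda,\rho)$, define
$$
\begin{gathered}
u=-2\sigma z_\lambda,\qquad M=e^{\rho z},\qquad A=M(1+\rho u),\qquad T=M(1+\lambda u),\\
B=M\big((1+\rho u)(1-\lambda u)+2\lambda\sigma u_\lambda\big).
\end{gathered}\tag{1}
$$
Direct differentiation gives
$$A=M-2\sigma M_\lambda,\qquad \rho T=\sigma M+\lambda A,\qquad \rho B=\rho A+2\lambda\sigma A_\lambda. \tag{2}$$
Put $a=\log A$, $b=\log B$, $\tau=\log T$. Define $\mathcal R(z)=R_1+(n-2)R_2$, where
$$
\begin{aligned}
R_1&=2D\tau+(2\sigma D+3)D(b-\tau)-\sigma\,D(b-\tau)\,D(b+\tau),\\
R_2&=2D\Big(\frac{\sigma a}{\rho}\Big)+\lambda\frac{e^{2a}-1-2a}{\rho^2}+(2\sigma D+1)D(a-\tau)-\sigma\,D(a-\tau)\,D(a+\tau).
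\end{aligned}\tag{3}
$$
There is no pole at $\rho=0$, because $a$ vanishes there.

For $x\in\mathbb R^n$ and $\omega\in S^{n-1}$, set $s=\langle x,\omega\rangle$. We evaluate all these functions at
$$\rho=|x|^2,\qquad \lambda=|x\wedge\omega|^2,\qquad\text{so that }\sigma=s^2,$$
and define
$$\xi=\omega+\frac{M-1}{\rho}\,s\,x,\qquad \eta=\frac1T\Big(A\omega-\frac{A-1}{\rho}\,s\,x\Big).$$

**Proposition 3.** *Let $z$ be real-analytic near $\{0\le\lambda\le\rho\}$, with $A,B,T>0$ on this set. Then the vectors $\eta(x,\omega)$ form the unit sphere bundle of a reversible, $O(n)$-invariant, strongly convex, real-analytic Finsler metric $F$ on $\mathbb R^n$, and*
$$T^2\,\mathrm{Ric}(x,\eta)=\mathcal R(z). \tag{4}$$
*If $M,A,B,T=1+O(\varepsilon)$ uniformly, with $\varepsilon$ small, then the fundamental tensor is $\delta_{ij}+O(\varepsilon)$ uniformly.*

*Proof.* **The metric.** Both $\xi$ and $\eta$ are analytic on $\mathbb R^n\times S^{n-1}$, odd in $\omega$, and $O(n)$-equivariant. Write $x=re_1$ and $\omega=\cos\vartheta\,e_1+\sin\vartheta\,e_2$, with $e_1,e_2$ orthonormal. Let $\Pi$ be their span. Then $\lambda=\rho\sin^2\vartheta$, and (2) gives, in the basis $e_1,e_2$,
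$$\xi=(M\cos\vartheta,\sin\vartheta),\qquad \xi_\vartheta=(-A\sin\vartheta,\cos\vartheta),\qquad \eta=T^{-1}(\cos\vartheta,A\sin\vartheta),$$
$$\langle\xi,\eta\rangle=1,\quad \langle\xi_\vartheta,\eta\rangle=\langle\xi,\eta_\vartheta\rangle=0,\quad \det(\xi,\xi_\vartheta)=T,\quad \det(\eta,\eta_\vartheta)=B/T^2. \tag{5}$$
If $\omega$ varies in a direction $e\perp\Pi$, then $s$ is stationary. So the derivatives of $\xi$ and $\eta$ in that direction are $e$ and $(A/T)e$.

The polar angle of $\eta$ has positive derivative in $\vartheta$, and $\eta$ lies in the same quadrant as $\omega$. Hence $\omega\mapsto\eta/|\eta|$ is a diffeomorphism of $S^{n-1}$ for each $x$. By the analytic inverse function theorem, $F(x,t\eta)=t$ for $t>0$ defines an analytic function on $\mathbb R^n\times(\mathbb R^n\setminus0)$. It is even in $y$ and $O(n)$-invariant.

By (5), $\xi$ is the differential of $F(x,\cdot)$ at $\eta$. The fundamental tensor $\mathbf g$ is therefore the differential of the Legendre map $t\eta\mapsto t\xi$. Also $\langle\xi_\vartheta,\eta_\vartheta\rangle=B/T$ by (5). It follows that $\Pi$ and $\Pi^\perp$ are $\mathbf g$-orthogonal and
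$$\mathbf g|_\Pi=\xi\otimes\xi+\frac TB\,\xi_\vartheta\otimes\xi_\vartheta,\qquad \det(\mathbf g|_\Pi)=\frac{T^3}{B},\qquad \mathbf g|_{\Pi^\perp}=\frac TA\langle\cdot,\cdot\rangle. \tag{6}$$
This proves strong convexity and the last assertion.

**The curvature.** By continuity and reversibility we may assume $\lambda>0$ and $s>0$. Let $\gamma$ be the geodesic with initial velocity $\eta$. By Noether's theorem, $x\wedge\xi=x\wedge\omega$ is constant along $\gamma$. So $\lambda$ is constant and $\gamma$ stays in $\Pi$.

We have $\dot\rho=2\langle x,\eta\rangle=2s/T$, hence $\dot s=1/T$. Use $s$ as a parameter and denote $\mathrm d/\mathrm ds$ by a prime. For a function $g(\lambda,\rho)$, for $r=\sqrt{\lambda+s^2}$, and for the polar angle $\theta$ of $\gamma$ in $\Pi$,
$$g'=2sDg,\quad \frac{g''}2=(2\sigma D+1)Dg,\quad \frac{r'}r=\frac s\rho,\quad \frac{r''}r=\frac{\lambda}{\rho^2},\quad \theta'=\pm\frac{\sqrt\lambda\,A}{\rho}. \tag{7}$$

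Along $\gamma$, covariant differentiation preserves $\mathbf g$. The Jacobi operator is symmetric, kills $\dot\gamma$, and has trace $\mathrm{Ric}$. Reflections in hyperplanes containing $\Pi$ are isometries fixing $\gamma$. Hence every line $\mathbb Re$ with $e\perp\Pi$ is parallel along $\gamma$ and is an eigenline of the Jacobi operator. These lines have a common eigenvalue $K_2$.

The $\mathbf g$-normal line to $\dot\gamma$ in $\Pi$ is then also a parallel eigenline, with some eigenvalue $K_1$. Thus $\mathrm{Ric}=K_1+(n-2)K_2$.

A nonvanishing Jacobi field in one of these lines has length $j$ satisfying $\ddot j+K_ij=0$. If we write $j=\sqrt T\,k$, this becomes
$$T^2K_i=-\frac{k''}{k}-\frac{\tau''}2+\frac{\tau'^2}4. \tag{8}$$

Killing fields restrict to Jacobi fields, and normal components of Jacobi fields are Jacobi fields. The rotation of $\Pi$ gives the field $re_2$. By (6), its normal component has length
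$$\sqrt{T^3/B}\,\det(\eta,re_2)=s\sqrt{T/B}.$$
Taking $k=se^{-b/2}$ in (8) gives
$$T^2K_1=\frac{b'}s+\frac{(b-\tau)''}2-\frac{b'^2-\tau'^2}4=R_1 .$$

A rotation mixing a unit vector $e\perp\Pi$ with a direction of $\Pi$ gives the field $r\cos(\theta-\theta_0)\,e$. By (6) we may take $k=k_0\cos(\theta-\theta_0)$, with $k_0=re^{-a/2}$. By (7), $k_0^2\theta'$ is constant, so $k''/k=k_0''/k_0-\theta'^2$. Therefore
$$T^2K_2=\frac{\lambda(A^2-1)}{\rho^2}+\frac{sa'}\rho+\frac{(a-\tau)''}2-\frac{a'^2-\tau'^2}4=R_2,$$
where we used $D(\sigma/\rho)=\lambda/\rho^2$. ∎

It remains to solve $\mathcal R(z)=K(\rho)T^2$.

## 3. Function spaces

For $\mu\in U$, let
$$d(\mu)=1+\operatorname{Re}\mu-|\operatorname{Im}\mu|,\qquad h(\mu)=2+\operatorname{Re}\mu .$$
The function $d$ is concave, and $d/\sqrt2$ is the distance to $\partial U$. The function $h$ is affine, with $h>\max(1,d)$ and $|\mu|\le2h(\mu)$. We work on the open set
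$$\Omega=\{(\lambda,\rho)\in U^2:\ h(\lambda)<\max(10,\,2h(\rho))\},$$
which contains $\{0\le\lambda\le\rho\}$. Its slices have the following properties.

- For fixed $\rho$, the $\lambda$-slice $\Delta_\rho$ is a triangle containing $0$ and $\rho$.
- For fixed $\lambda$, the $\rho$-slice is convex, contains $\lambda$, and is stable under adding positive real numbers.

From now on $d$ and $h$ without an argument mean $d(\rho)$ and $h(\rho)$. Put
$$\delta=d+|\sigma|,\qquad \kappa=\frac{h}{h(\lambda)},\qquad m=d^{-1/4}h^{-1},\qquad w=m\,\kappa^{7/8}.$$
Constants implied by $\lesssim$ and $\asymp$ depend only on $n$ and on fixed exponents. On $\Omega$ we have $\kappa\ge1/10$, and so
$$|\lambda|,|\sigma|\lesssim h,\qquad h^{-5/4}\le m\lesssim w,\qquad |\lambda|\,w/h\lesssim m. \tag{9}$$

**Lemma 4.** *Let $f,g$ be holomorphic on $\Omega$, and let $W$ be a product of powers of $d,h,\kappa,\delta$.*

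**(a)** *If $|g|\lesssim W$ for $|\rho|\ge\frac12$, then $|g|\lesssim W$ on $\Omega$. In the region $|\rho|\ge\frac12$ we have $|\rho|\asymp h$.*

**(b)** *If $|\sigma g|\lesssim W$, then $|g|\lesssim W/\delta$.*

**(c)** *For $k>0$, the operator $2\sigma D+k$ is invertible on holomorphic functions on $\Omega$, with inverse*
$$S_kf=\frac12\int_0^1t^{k/2-1}f(\lambda,\lambda+t\sigma)\,\mathrm dt .$$
*We have $DS_k=S_{k+2}D$. If $k\ge2$ and $0\le p-q<\frac k2-\frac14$, then*
$$|f|\lesssim d^{-1/4}h^{-p}\kappa^q\quad\Longrightarrow\quad|S_kf|\lesssim\delta^{-1/4}h^{-p}\kappa^q .$$

**(d)** *If $|Dg|\lesssim d^{-1/4}h^{-p}$ with $p\in\{1,2\}$, then $g_\infty(\lambda)=\lim_{t\to+\infty}g(\lambda,\rho+t)$ exists, is independent of $\rho$, and satisfies $|g-g_\infty|\lesssim h^{3/4-p}$. If moreover $p=1$ and $g$ vanishes on $\sigma=0$, then $|g|\lesssim h(\lambda)^{-1/4}$.*

*Proof.* (a) If $(\lambda,\rho)\in\Omega$ and $|\rho|\le\frac12$, then $\{\lambda\}\times\{|\rho|\le\frac12\}\subset\Omega$. All weights are comparable to $1$ on this disc. Apply the maximum principle.

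(b) This is clear for $|\sigma|\ge d/2$. The disc $|\lambda-\rho|\le d/2$ lies in $\Delta_\rho$, and on it $\kappa\asymp1$ and $\delta\asymp d$. Apply the maximum principle in $\lambda$.

(c) Integration by parts gives $(2\sigma D+k)S_kf=f$, and differentiation gives $DS_k=S_{k+2}D$. Uniqueness holds because the homogeneous solution $\sigma^{-k/2}$ is unbounded at $\rho=\lambda$.

For the estimate, assume $\sigma\neq0$ and deform the path of integration to
$$\lambda+t\sigma=\rho_v:=\lambda+v\sigma+v(1-v)|\sigma|,\qquad 0\le v\le1 .$$
This path stays in the $\rho$-slice. On it, $\operatorname{Re}t\ge v^2$, $|t|\le2v$ and $|\mathrm dt|\le2\,\mathrm dv$. Concavity gives $d(\rho_v)\ge v(1-v)\delta$ and $h(\rho_v)\ge vh$. The claim follows because
$$\int_0^1v^{k/2-5/4-(p-q)}(1-v)^{-1/4}\,\mathrm dv<\infty .$$

(d) Integrate $Dg$ along the ray $\rho+t$, using $\int_0^\infty t^{-1/4}(h+t)^{-p}\,\mathrm dt\lesssim h^{3/4-p}$. Two such rays give the same limit, since $Dg\to0$ uniformly between them. For the last assertion, compare the values at $\rho$ and at $\lambda$. ∎

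We use the estimate in (c) for $k=2$ with $(p,q)=(1,\frac78)$, and for $k\in\{3,5\}$ with $(p,q)=(1,0)$ or $(2,\frac78)$.

The following spaces consist of holomorphic functions on $\Omega$ satisfying $g(\bar\lambda,\bar\rho)=\overline{g(\lambda,\rho)}$. All our constructions preserve this reality condition. The norms are
$$
\begin{aligned}
\|f\|_{\mathcal Y}&=\sup|f|/m,\\
\|g\|_{\mathcal E}&=\sup h(\lambda)^{1/4}|g|+\|Dg\|_{\mathcal Y},\\
\|g\|_{\mathcal A}&=\|Dg\|_{\mathcal Y}+\|\sigma D^2g\|_{\mathcal Y},\qquad\text{for $g$ vanishing on }\sigma=0,\\
\|z\|_{\mathcal X}&=\sup h^{5/4}|z|+\sup\frac hm|Dz|+\|\lambda u\|_{\mathcal A}+\|\sigma u\|_{\mathcal A}+\|\lambda\sigma u_\lambda\|_{\mathcal A},
\end{aligned}
$$
where $u=-2\sigma z_\lambda$ as before.

Applying Lemma 4(d) to $g$ and to $\sigma Dg$ gives
$$|g|+|\sigma Dg|\lesssim h(\lambda)^{-1/4}\|g\|_{\mathcal A}. \tag{10}$$
Hence $\mathcal A\subset\mathcal E$ continuously, and $\|g_1g_2\|_{\mathcal A}\lesssim\|g_1\|_{\mathcal A}\|g_2\|_{\mathcal A}$ by the Leibniz rule. All four spaces are real Banach spaces, since norm convergence implies locally uniform convergence.

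Define
$$\mathcal L_\pm g=2\lambda\sigma g_\lambda+(2\nu\sigma\pm\lambda)g,\qquad Pz=2z+(2\sigma D+3)u .$$

**Lemma 5.** *The map $\mathcal R$ is analytic from a neighbourhood of $0$ in $\mathcal X$ to $\mathcal Y$. It satisfies $\mathcal R(0)=0$, and its derivative at $0$ is*
$$L=D\circ\mathcal L_+\circ P .$$

*Proof.* The map $z\mapsto\rho z$ is bounded from $\mathcal X$ to $\mathcal E$. Since $\rho u=\lambda u+\sigma u$, formula (1) and the power series of the logarithm show that $a-\rho z$, $b-\rho z$ and $\tau-\rho z$ are analytic functions of $z$ with values in $\mathcal A$.

So $a,b,\tau$ are analytic with values in $\mathcal E$, while $a-\tau$ and $b-\tau$ are analytic with values in $\mathcal A$. Together with (10), this handles every term of (3) except the first two terms of $R_2$.

For those, let $a_1,a_2,\ldots\in\mathcal E$ have norm at most $1$ and vanish on $\rho=0$. The functions
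$$D(\sigma a_1/\rho)=\frac{\lambda a_1}{\rho^2}+\frac{\sigma Da_1}\rho,\qquad\qquad \frac{\lambda a_1\cdots a_k}{\rho^2}\quad(k\ge2)$$
are holomorphic on $\Omega$. For $|\rho|\ge\frac12$ they are $\lesssim h(\lambda)^{3/4}h^{-2}+m\lesssim m$, uniformly in $k$. By Lemma 4(a) this holds on all of $\Omega$. Expanding $e^{2a}$ proves analyticity.

The linear parts of $a$, $\tau$ and $b-\tau$ are, respectively,
$$\rho(z+u),\qquad \tau_1=\rho z+\lambda u,\qquad b_1=(\sigma-\lambda)u+2\lambda\sigma u_\lambda .$$
Put $\Psi=Pz$. The linear part of $R_2$ is
$$D\big[2\sigma(z+u)+(2\sigma D-1)(\sigma u)\big]=D(\sigma\Psi).$$
The linear part of $R_1$ is $D[2\tau_1+(2\sigma D+1)b_1]$. Here the bracket equals
$$2\rho z+(3\sigma+\lambda)u+2\sigma(\sigma-\lambda)Du+2\lambda\sigma(2\sigma D+3)u_\lambda .$$
This is $2\lambda\sigma\Psi_\lambda+\rho\Psi$, because $\Psi_\lambda=2z_\lambda+(2\sigma D+3)u_\lambda-2Du$. Adding the two contributions gives $Lz=D\mathcal L_+\Psi$. ∎

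The same computation gives
$$Lz=2D\tau_1+(2\sigma D+3)Db_1+(n-2)D(\sigma Pz). \tag{11}$$

## 4. A bounded right inverse of $L$

For $g$ holomorphic on $\Omega$, define a holomorphic function on $U$ by
$$(Ig)(\rho)=\int_0^1t^{\nu-1}(1-t)^{-1/2}g(t\rho,\rho)\,\mathrm dt .$$

### 4.1. The equations along the fibres

**Lemma 6.** *Let $\chi,g$ be holomorphic on $\Omega$.*

**(a)** *If $I\chi=0$, there is a unique holomorphic function $\Psi_1$ on $\Omega$ with $\mathcal L_-\Psi_1=\chi$.*

**(b)** *If $|\mathcal L_+g|\lesssim w$ or $|\mathcal L_-g|\lesssim w$, then $|g|\lesssim w/h$.*

*Proof.* We use the identity
$$\big(\lambda^\nu\sigma^{\mp1/2}g\big)_\lambda=\tfrac12\lambda^{\nu-1}\sigma^{-1\mp1/2}\,\mathcal L_\pm g. \tag{12}$$

(a) Nonzero homogeneous solutions are singular at $\lambda=0$, which gives uniqueness. For $\rho\ne0$ put $\zeta=\lambda/\rho$. Integrating (12) from $0$ and from $\rho$ gives two solutions,
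$$
\begin{aligned}
g^0&=\frac{(1-\zeta)^{-1/2}}{2\rho}\int_0^1t^{\nu-1}(1-t\zeta)^{-1/2}\chi(t\lambda,\rho)\,\mathrm dt, &&\zeta\notin[1,\infty),\\
g^1&=-\frac{\zeta^{-\nu}}{2\rho}\int_0^1t^{-1/2}(1-t+t\zeta)^{\nu-1}\chi(\rho-t\sigma,\rho)\,\mathrm dt, &&\zeta\notin(-\infty,0].
\end{aligned}
$$
Both are jointly holomorphic where defined. For $0<\zeta<1$,
$$2\rho\,\zeta^\nu(1-\zeta)^{1/2}(g^0-g^1)=I\chi=0 .$$
Their common domain in $\Delta_\rho$ is connected, so they glue to a holomorphic function $\Psi_1$ on $\Omega\setminus\{\rho=0\}$.

The formula for $g^0$ gives
$$|\Psi_1|\le\tfrac12|\sigma|^{-1/2}\int_0^1\big||\rho|-t|\lambda|\big|^{-1/2}\,|\chi(t\lambda,\rho)|\,\mathrm dt .$$
So $\Psi_1$ is bounded near every point $(\lambda,0)$ with $\lambda\ne0$. It is also bounded near $(0,0)$, by the maximum principle on $|\lambda|\le\frac12$. Riemann's extension theorem finishes the proof.

(b) By Lemma 4(a) we may assume $|\rho|\ge\frac12$.

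Suppose first that $|\lambda|\le|\rho|/2$. Integrate (12) along $[0,\lambda]$. On this segment $|\rho-t\lambda|\asymp h$ and $h(t\lambda)\ge t\,h(\lambda)$. Hence
$$|g|\lesssim\frac wh\int_0^1t^{\nu-1-7/8}\,\mathrm dt\lesssim \frac wh.$$

Now let $|\lambda|>|\rho|/2$. Then $|\lambda|\asymp h(\lambda)\asymp h$ and $w\asymp m$. By continuity we may assume $\lambda/\rho\notin\mathbb R$.

For $\mathcal L_-$, integrate (12) along $[\rho,\lambda]$, on which $\kappa\asymp1$. This gives
$$h^\nu|\sigma|^{1/2}|g|\lesssim h^{\nu-1}m\,|\sigma|^{1/2},$$
as required.

For $\mathcal L_+$, consider the disc with centre $|\rho|/4$ and radius $|\rho|/8$. It lies in $\Delta_\rho$. On it $\kappa\asymp1$, and $|g|\lesssim m/h$ by the first case. Its radius is $\gtrsim h$ and its distance from $\lambda$ is $\lesssim h$.

We can therefore choose $\lambda_*$ in this disc so that the angle between $\lambda_*-\lambda$ and $\rho-\lambda$ is at least a fixed positive constant, and so that $[\lambda_*,\lambda]$ misses $0$. For $\mu$ on this segment,
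$$|\rho-\mu|\gtrsim|\sigma|+|\mu-\lambda|,\qquad h(\mu)\asymp h .$$
Integrating (12) along it gives
$$h^\nu|\sigma|^{-1/2}|g|\lesssim h^{\nu-3/2}m+h^{\nu-1}m\int_0^\infty(|\sigma|+t)^{-3/2}\,\mathrm dt\lesssim h^{\nu-1}m\,|\sigma|^{-1/2}.$$
Thus $|g|\lesssim m/h$. ∎

### 4.2. The Abel equation

**Lemma 7.** *Let $\|f\|_{\mathcal Y}\le1$ and $f_1=2S_2f$, so that $D(\sigma f_1)=f$. There is a holomorphic function $c$ on $U$, depending linearly on $f$, such that*
$$\chi=f_1-2\nu c(\rho)-\lambda\,\frac{c(\rho)-c(\lambda)}{\sigma}$$
*satisfies $I\chi=0$, and*
$$|c(\rho)|\lesssim m,\qquad |c'(\rho)|\lesssim m/h,\qquad |\chi|\lesssim w .$$

*Proof.* Put $N=If_1$ and
$$c(\rho)=\frac1{2\pi}\int_0^1t^{\nu-1/2}(1-t)^{-1/2}N(t\rho)\,\mathrm dt. \tag{13}$$
Let $\mathrm B$ be Euler's beta function. The operator
$$c\longmapsto I\Big[2\nu c(\rho)+\lambda\frac{c(\rho)-c(\lambda)}{\sigma}\Big]$$
multiplies $\rho^k$ by
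$$2\nu\,\mathrm B(\nu,\tfrac12)+\sum_{j=1}^k\mathrm B(\nu+j,\tfrac12)=2(\nu+k)\,\mathrm B(\nu+k,\tfrac12)=\frac{2\pi}{\mathrm B(\nu+k+\frac12,\frac12)} .$$
The first equality follows by induction on $k$. The operator in (13) multiplies $\rho^k$ by the reciprocal of this number. Hence $I\chi=0$ near $0$, and therefore on $U$.

For the estimates, assume $|\rho|\ge\frac12$. In the integrals defining $N$ and $c$, deform the path to
$$t\rho=\mu_v:=v\operatorname{Re}\rho+iv^2\operatorname{Im}\rho,\qquad 0<v<1 .$$
On this path $0<\operatorname{Re}t<1$, $|t|\le v$, $|1-t|\ge1-v$ and $|\mathrm dt|\le2\,\mathrm dv$.

Put $\delta_v=d+(1-v)h$. Since $h=d+1+|\operatorname{Im}\rho|$, we have
$$d(\mu_v)=vd+(1-v)(1+v|\operatorname{Im}\rho|)\ge\tfrac12v\delta_v,\qquad vh\le h(\mu_v)\le\max(2,h). \tag{14}$$
In particular, the disc with centre $\mu_v$ and radius $d(\mu_v)/2$ lies in $\Delta_\rho$. We also use the following bound, obtained by splitting the integral at $v=\frac12$:
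$$\int_0^1v^p(1-v)^{-1/2}\delta_v^{-q}\,\mathrm dv\lesssim d^{1/2-q}h^{-1/2}\qquad(p>-1,\ q>\tfrac12). \tag{15}$$

By Lemma 4(c), $|f_1|\lesssim w$. Since $\sigma Df_1=f-f_1$, Lemma 4(b) gives $|Df_1|\lesssim w/\delta$. At $(\mu_v,\rho)$ we have $\kappa\le1/v$ and $\delta\gtrsim\delta_v$. Using Cauchy's estimate in $\lambda$ on the disc above, we obtain at this point
$$|f_1|\lesssim m\,v^{-7/8},\qquad |\lambda(f_1)_\lambda|+|\rho Df_1|\lesssim \frac{h\,m\,v^{-7/8}}{\delta_v}.$$
Now $\rho N'=I[\lambda(f_1)_\lambda+\rho Df_1]$ and $\nu\ge1$. So (15) gives
$$|N|\lesssim m,\qquad |N'|\lesssim m\,(dh)^{-1/2}=d^{-3/4}h^{-3/2}.$$
By Lemma 4(a) these bounds hold on all of $U$.

Insert them in (13) and its derivative. By (14) and (15),
$$|c|\lesssim m\int_0^1v^{\nu-7/4}(1-v)^{-1/2}\,\mathrm dv\lesssim m,$$
$$|c'|\lesssim h^{-3/2}\int_0^1v^{\nu-7/4}(1-v)^{-1/2}\delta_v^{-3/4}\,\mathrm dv\lesssim d^{-1/4}h^{-2}=\frac mh .$$
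Again these bounds extend to $|\rho|<\frac12$.

Finally, $\chi=2S_2\big(f-\lambda c'(\rho)\big)-2\nu c(\rho)$ and $|\lambda c'(\rho)|\lesssim m$. So $|\chi|\lesssim w$ by Lemma 4(c). ∎

### 4.3. The right inverse

**Proposition 8.** *There is a bounded linear map $\Lambda:\mathcal Y\to\mathcal X$ with $L\Lambda=\mathrm{id}$.*

*Proof.* Let $\|f\|_{\mathcal Y}\le1$. Every construction below is linear in $f$.

**Step 1: solving $D\mathcal L_+\Psi=f$.** Take $c$ and $\chi$ from Lemma 7. By Lemma 6 there is $\Psi_1$ with $\mathcal L_-\Psi_1=\chi$ and $|\Psi_1|\lesssim w/h$. Put
$$\Psi=c(\rho)+\sigma\Psi_1 .$$
Since $\mathcal L_+(\sigma\Psi_1)=\sigma\mathcal L_-\Psi_1$, we have
$$\mathcal L_+\Psi=(2\nu\sigma+\lambda)c(\rho)+\sigma\chi=\lambda c(\lambda)+\sigma f_1 .$$
Hence $D\mathcal L_+\Psi=f$.

The equation for $\Psi_1$ gives $|\lambda\sigma(\Psi_1)_\lambda|\lesssim w$, so $|\Psi|+|\lambda\Psi_\lambda|\lesssim w$. Moreover,
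$$\mathcal L_+D\Psi=f-2\lambda\Psi_\lambda-2\nu\Psi .$$
Lemma 6(b) and (9) therefore give
$$|D\Psi|\lesssim w/h,\qquad |\lambda D\Psi|\lesssim m. \tag{16}$$

We can also write $\mathcal L_+\Psi=2(\lambda\partial_\lambda+\nu)(\sigma\Psi)+3\lambda\Psi$. Applying $D$ gives
$$2(\lambda\partial_\lambda+\nu)D(\sigma\Psi)=f-3\lambda D\Psi .$$
On holomorphic functions, the inverse of $\lambda\partial_\lambda+\nu$ is $g\mapsto\int_0^1t^{\nu-1}g(t\lambda,\rho)\,\mathrm dt$. It is bounded on $\mathcal Y$, because $m$ depends only on $\rho$. Thus
$$|D(\sigma\Psi)|\lesssim m. \tag{17}$$

**Step 2: solving $Pz=\Psi$.** Define the average
$$Vg=\int_0^1g(\rho-t\sigma,\rho)\,\mathrm dt=\frac1\sigma\int_\lambda^\rho g(\mu,\rho)\,\mathrm d\mu,$$
and put
$$\psi=S_3\Psi,\qquad E=S_1\psi,\qquad Z=VE,\qquad z=D(\sigma Z)+\tfrac12Z .$$
We have $(\sigma Z)_\lambda=-E$, that is, $\sigma Z_\lambda=Z-E$. Hence
$$u=-2\sigma z_\lambda=2\sigma DE+E-Z=\psi-Z .$$
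Since $2z=(2\sigma D+3)Z$, it follows that $Pz=(2\sigma D+3)\psi=\Psi$. So $Lz=f$. We set $\Lambda f=z$.

**Step 3: bounds for $z$ and $Dz$.** We have
$$D\psi=S_5D\Psi,\qquad DE=S_3D\psi,\qquad 2\sigma D^2E=D\psi-3DE.$$
By (16) and Lemma 4(b),(c),
$$|D\psi|+|DE|\lesssim\delta^{-1/4}h^{-2}\kappa^{7/8}\le w/h,\qquad |D^2E|\lesssim\delta^{-5/4}h^{-2}\kappa^{7/8}. \tag{18}$$
The equations defining $\psi$ and $E$ give
$$E=\tfrac13c(\rho)+\sigma E_1,\qquad E_1=\tfrac13(\Psi_1-2D\psi)-2DE,\qquad |E_1|\lesssim w/h .$$
Consequently,
$$Z=\tfrac13c(\rho)+\sigma Z_1,\qquad Z_1=\int_0^1t\,E_1(\rho-t\sigma,\rho)\,\mathrm dt .$$
At the point $(\rho-t\sigma,\rho)$ we have $\kappa\le(1-t)^{-1}$, and $(1-t)^{-7/8}$ is integrable. Hence $|Z_1|+|V(DE)|\lesssim m/h$.

Differentiating $\sigma Z=\int_\lambda^\rho E\,\mathrm d\mu$ gives $D(\sigma Z)=\frac13c(\rho)+\sigma V(DE)$. Therefore
$$DZ=V(DE)-Z_1,\qquad z=\tfrac12Z+\tfrac13c(\rho)+\sigma V(DE),$$
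$$Dz=\tfrac12DZ+\tfrac13c'(\rho)+(DE)(\rho,\rho)+\sigma V(D^2E).$$
Thus $|z|\lesssim m$, and the first three terms of $Dz$ are $\lesssim m/h$. For the last term, (18) gives
$$|\sigma V(D^2E)|\lesssim h^{-2}|\sigma|\int_0^1(d+t|\sigma|)^{-5/4}(1-t)^{-7/8}\,\mathrm dt\lesssim d^{-1/4}h^{-2}.$$
So $|Dz|\lesssim m/h$. In Lemma 4(d) we have $z_\infty=0$, because $|z|\lesssim m$. We conclude that
$$|z|\lesssim h^{-5/4},\qquad |Dz|\lesssim m/h. \tag{19}$$

**Step 4: the three $\mathcal A$-norms.** The functions $\lambda u$, $\sigma u$ and $\lambda\sigma u_\lambda$ vanish on $\sigma=0$. Put $G=\Psi-2z=(2\sigma D+3)u$. Then
$$(2\sigma D+5)D(\lambda u)=\lambda DG,\qquad (2\sigma D+3)D(\sigma u)=D(\sigma G).$$
Both right sides are $\lesssim m$, by (16), (17) and (19). Lemma 4(c) bounds $D(\lambda u)$ and $D(\sigma u)$ in $\mathcal Y$. The equations themselves then bound $\sigma D^2(\lambda u)$ and $\sigma D^2(\sigma u)$ in $\mathcal Y$. Thus
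$$\|\lambda u\|_{\mathcal A}+\|\sigma u\|_{\mathcal A}\lesssim1.$$

Finally, (11) gives
$$(2\sigma D+3)Db_1=f-2D(\rho z+\lambda u)-(n-2)D(\sigma\Psi).$$
The right side is $\lesssim m$, so the same argument yields $\|b_1\|_{\mathcal A}\lesssim1$. Since $2\lambda\sigma u_\lambda=b_1-\sigma u+\lambda u$, we obtain $\|z\|_{\mathcal X}\lesssim1$. ∎

## 5. Proof of Theorem 1

Regard $K$ as the function $(\lambda,\rho)\mapsto K(\rho)$ on $\Omega$. By (9), $\|K\|_{\mathcal Y}\lesssim\varepsilon$. Near the origin of $\mathcal Y\times\mathcal Y$, define
$$\mathcal F(f,K)=\mathcal R(\Lambda f)-K\,T(\Lambda f)^2 .$$
The function $T^2=e^{2\tau}$ depends analytically on $z\in\mathcal X$ in the supremum norm. By Lemma 5 and Proposition 8, $\mathcal F$ is therefore an analytic map into $\mathcal Y$, with
$$\mathcal F(0,0)=0,\qquad \partial_f\mathcal F(0,0)=L\Lambda=\mathrm{id}.$$
For small $\varepsilon$, the implicit function theorem gives $f$ with $\mathcal F(f,K)=0$ and $\|f\|_{\mathcal Y}\lesssim\varepsilon$.

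Put $z=\Lambda f$. It is real-valued and real-analytic near $\{0\le\lambda\le\rho\}$, and $\|z\|_{\mathcal X}\lesssim\varepsilon$. By (1) and (10), the functions $M,A,B,T$ are uniformly $1+O(\varepsilon)$.

Proposition 3 now gives a reversible, $O(n)$-invariant, real-analytic Finsler metric $F$. By (4),
$$\mathrm{Ric}(x,\eta)=T^{-2}\mathcal R(z)=K(|x|^2)$$
for every $F$-unit vector $\eta$. By homogeneity, $\mathrm{Ric}=K(|x|^2)F^2$.

The $O(n)$-invariance gives the stated form of $F$, and Proposition 3 gives the bound on the fundamental tensor. In particular, $F$ is uniformly equivalent to the Euclidean norm, so it is complete. ∎

**Remark.** The mechanism is already visible in polynomials. From $L=D\mathcal L_+P$ one checks that
$$L\left(\frac{(11n-4)\rho+(n-2)\lambda}{24(n^2-1)}\right)=\rho .$$
Functions $z$ independent of $\lambda$ give Riemannian metrics. So at the linearized level, the nonconstant Einstein factor $|x|^2$ is produced by adding one non-Riemannian term. Its coefficient vanishes exactly when $n=2$, the dimension in which the Riemannian Schur lemma fails.
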